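\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\td}{\operatorname{trdeg}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{pro}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{oss}[teo]{Remark}

\begin{document}
\title{Infinitesimal invariants and a Torelli theorem for Chow rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a smooth complex projective variety of Albanese dimension at least two, we consider its rational Chow ring as an abstract ring. We prove that this ring reconstructs the field of complex numbers and, up to isogeny, the Picard variety: every isomorphism of Chow rings acts on $\Pic^0$ as a field automorphism followed by a quasi-isogeny. In particular, two abelian varieties of dimension at least two have isomorphic rational Chow rings if and only if one is isogenous to a conjugate of the other. We also recover from Chow rings the Hodge structures generated by holomorphic forms of any degree. No genericity is assumed.
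\end{abstract}

\section*{Introduction}
The infinitesimal invariant of an algebraic cycle can determine the variety on which the cycle lies. Griffiths \cite{grif} discovered this for the difference of the two trigonal series on a generic curve of genus $4$. After the work of Green \cite{green} and Voisin \cite{voi1}, Collino and Pirola \cite{cp} found the same phenomenon for the Ceresa cycle in genus $3$. Raviolo \cite{rav} extended Griffiths' theorem to base-point-free pencils of degree $g-1$ on a generic curve of genus $g\geqslant4$. More recently, Verni \cite{verni} and Voisin \cite{voi4} have used the square of the invariant to study quadratic relations among divisors in the Chow ring.

These Torelli theorems concern one particular cycle on a generic curve, and the variation of Hodge structure is part of their data. It is natural to ask what the cycles know by themselves. \emph{Does the Chow ring of a complex variety, as an abstract ring, determine its periods?}

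For a curve the answer is no, since the abstract group $\Pic^0$ depends only on the genus. In higher dimension, Mumford's theorem \cite{mum} shows that holomorphic forms influence the size of Chow groups, and Bloch \cite[Lecture 1]{bloch} suggested that for surfaces zero-cycles and transcendental Hodge structures should be equivalent data. Two ambiguities are unavoidable. A variety $X$ has the same Chow ring as its conjugates $X^\sigma$, $\sigma\in\Aut(\C)$, and isogenous abelian varieties have the same rational Chow ring.

In this paper we show that, for the periods of $1$-forms, there is no other ambiguity as soon as the Albanese dimension is at least two. Chow groups have rational coefficients throughout.

\medskip
\emph{Let $X$ and $Y$ be smooth complex projective varieties, with $X$ of Albanese dimension at least two. Every ring isomorphism $\CH^*(X)\to\CH^*(Y)$ induces on $\Pic^0(X)\otimes\Q$ the composition of a unique automorphism $\sigma$ of $\C$ with a unique quasi-isogeny $\Pic^0(X^\sigma)\to\Pic^0(Y)$} (Theorem \ref{main} and Corollary \ref{ring}).

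\medskip
The isomorphism is not assumed to be algebraic, continuous or graded. It follows that an abelian variety of dimension at least two is determined, up to isogeny and conjugation, by its Chow ring, by its Grothendieck ring, or by its Pontryagin ring of zero-cycles (Corollary \ref{ab}). For instance, the Chow ring of the square of a complex elliptic curve knows whether the $j$-invariant is algebraic. The assumption on the Albanese dimension is necessary, and isogeny cannot be replaced by isomorphism, even with integral coefficients (Remark \ref{sharp}).

We then pass to forms of higher degree (Theorem \ref{periods}). If $X$ is irregular, the graded ring $\CH^*(X\times X)$, with the subrings coming from the two factors, determines up to conjugation of $X$ the rational Hodge structure generated by $H^{p,0}(X)$, for every $p$. For arbitrary $X$, such as a K3 surface or a hypersurface, the same holds with $\CH^*(X\times A)$, where $A$ is an abelian surface.

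The closest earlier results belong to anabelian geometry. Bogomolov and Tschinkel \cite{bt}, Cadoret and Pirutka \cite{cap} and Topaz \cite{topaz} reconstruct fields from their Milnor K-theory. We follow the plan of \cite{topaz}, which is to recover algebraic dependence and then apply a theorem of Evans and Hrushovski \cite{eh}. There the first step rests on valuations, while here it rests on the infinitesimal invariant. Zilber \cite{zil} and Castle and Hasson \cite{ch} reconstruct an abelian variety from its group of points together with the subset given by a suitable subvariety. In our setting no such subset is given. Fu and Vial \cite{fv} prove a Torelli theorem for Chow motives of K3 surfaces, where the isomorphisms are algebraic correspondences from the start.

The paper consists of three sections. The first collects the properties of the infinitesimal invariant and the other tools that we use. In the second we prove the Torelli theorem, and in the third we treat zero-cycles.

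\section{The infinitesimal invariant for products of divisors}\label{s1}

By a \emph{field} we mean a countable algebraically closed subfield of $\C$, unless we speak of a function field. A field is \emph{small} if it has finite transcendence degree over $\Q$, and \emph{large} otherwise. Every variety and every cycle is defined over a small field. Abelian subvarieties and homomorphisms of abelian varieties defined over a field $F$ are again defined over $F$. A \emph{quasi-isogeny} is an invertible element of $\Hom(A,B)\otimes\Q$.

The \emph{locus} over $F$ of a complex point of an $F$-variety is the smallest closed $F$-subvariety $Z$ containing it. The point is then called an \emph{$F$-generic} point of $Z$. The group $\Aut(\C/F)$ is transitive on the $F$-generic points of $Z$. Points are \emph{independent} over $F$ if together they form a generic point of the product of their loci.

\begin{lem}\label{gen}
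Let $S$ be a smooth projective variety over $F$. Every complex point of $S$ is rationally equivalent to an integral combination of $F$-generic points.

If $Z$ is an irreducible closed $F$-subvariety of an abelian variety, the differences of independent $F$-generic points of $Z$ generate, as a group, the abelian subvariety $\langle Z-Z\rangle$ spanned by $Z-Z$.
\end{lem}
\begin{proof}
Join the given point to a generic one by an irreducible curve. Only countably many points of this curve are not $F$-generic in $S$, and on its normalization every divisor can be moved off a countable set. This proves the first assertion. For the second, apply the first to a resolution of $Z$, and note that any two generic points are both independent of some third one.
\end{proof}

Let $X$ be a smooth connected complex projective variety, with a fixed model over a small field $k$. All fields considered in connection with $X$ contain $k$. For such a field $F$, the ring $\CH^*(X_F)$ injects into $\CH^*(X)$, and $\Aut(\C/F)$ acts on $\CH^*(X)$ by ring automorphisms. We put
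\[
P=\Pic^0(X),\qquad V=\Lie P=H^1(X,\mathcal O_X),
\]
and we write $B_\Q=B(\C)\otimes\Q$ for an abelian variety $B$.

Fix a $\Q$-vector space $M$ with $P_\Q\subset M\subset\CH^1(X)$, and let $M(F)=M\cap\CH^1(X_F)$. This is a countable group. Since the N\'eron--Severi group is defined over $k$, every $x\in M$ can be written $x=a+x_0$ with $a\in M(k)$ and $x_0\in P(\C)$. In particular $M$ is stable under $\Aut(\C/k)$. We denote by $F_x$ the algebraic closure of $F(x_0)$. It is the smallest field $L\supset F$ with $x\in M(L)$.

Let $\Omega_F=\Omega^1_{\C/F}$. Its dual is the space $\Der_F$ of $F$-derivations of $\C$. Spreading out $x_0$ gives a normal function with values in the constant family $P$. The \emph{infinitesimal invariant} of $x$ is its differential
\[
\delta_Fx\in V\otimes\Omega_F,
\]
that is, the pull-back by $x_0$ of the tautological invariant $1$-form of $P_F$. It is $\Q$-linear in $x$. We write $\partial x\in V$ for its value on $\partial\in\Der_F$. The map $\partial\mapsto\partial x$ has kernel $\Der_{F_x}$, and its image is the tangent space at $x_0$ to the locus of $x_0$. Hence the rank of $\delta_Fx$ is $\td(F_x/F)$. Applying this in $P/B$, for an abelian subvariety $B\subset P$, we get
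\begin{equation}\label{coset}
\delta_Fx\in\Lie B\otimes\Omega_F\iff x\in M(F)+B_\Q .
\end{equation}

For $x,y\in M$ we define $\langle x,y\rangle_F\in H^2(X,\mathcal O_X)\otimes\bigwedge^2\Omega_F$ by
\[
\langle x,y\rangle_F(\partial,\partial')=\partial x\cup\partial'y-\partial'x\cup\partial y .
\]
This pairing is symmetric, and it vanishes if $x\in M(F)$. It is the infinitesimal invariant of the cycle $xy\in\CH^2(X)$. Our first tool is the following form of Mumford's theorem (see \cite{mum}, \cite{voi2} and \cite[Section 2]{voi4}).

\begin{pro}\label{mumford}
If $\sum_ix_iy_i=0$ in $\CH^2(X)$, then $\sum_i\langle x_i,y_i\rangle_F=0$.
\end{pro}
\begin{proof}
There is a smooth affine $F$-variety $S$, with function field embedded in $\C$, such that the $x_i$, the $y_i$ and the relation extend to $X_F\times S$. The cycle class in Hodge cohomology, followed by the K\"unneth projection, is a ring homomorphism
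\[
\CH^*(X_F\times S)\longrightarrow\bigoplus_pH^p(X_F,\mathcal O)\otimes H^0(S,\Omega^p_S).
\]
On divisors it gives the differential of the normal function \cite{voi1}. Its value on the relation is, up to sign, the asserted equality.
\end{proof}

We call an abelian subvariety $B\subset P$ \emph{null} if $B_\Q\cdot B_\Q=0$ in $\CH^2(X)$. Recall that $X$ has Albanese dimension at least two if and only if $V\cup V\neq0$.

\begin{lem}\label{cup}
\textup{(i)} If $v\in V$ is nonzero and $v\cup v_1=v\cup v_2=0$, then $v_1\cup v_2=0$. In particular, if $X$ has Albanese dimension at least two, then $v\cup V\neq0$ for every $v\neq0$.

\textup{(ii)} Every elliptic curve in $P$ is null. Every subspace $U\subset V$ with $\dim U\geqslant2$ and $U\cup U=0$ is contained in $\Lie B$ for some null $B$.
\end{lem}
\begin{proof}
By complex conjugation, (i) becomes a statement on wedge products of holomorphic $1$-forms, and it is checked pointwise.

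If $f$ is a morphism from $X$ to a smooth curve $\Gamma$, then $f^*\Pic^0(\Gamma)$ is null. An elliptic curve in $P$ is of this form, with $\Gamma$ its dual. The assertion on $U$ follows from the Castelnuovo--de Franchis theorem \cite{cat}: a space of holomorphic $1$-forms of dimension at least two, with zero wedge products, is pulled back from a curve.
\end{proof}

By a \emph{curve in $P$} we mean a triple $(C,o,e)$, where $C$ is a smooth connected projective curve, $o\in C$, and $e:C\to P$ is a morphism with $e(o)=0$. It is \emph{generating} if $e(C)$ spans $P$. If $\td(L/F)\leqslant1$, every element of $M(L)$ has the form $a+e(u)$, with $a\in M(F)$, $(C,o,e)$ defined over $F$ and $u\in C(L)$.

A curve in $P$ is given by a divisor class $\lambda$ on $C\times X$. The correspondence $\lambda^2$ respects rational equivalence, so we have the reciprocity law (compare \cite{som})
\begin{equation}\label{rec}
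\sum_un_u\,e(u)^2=0\ \text{ in }\CH^2(X)\qquad\text{whenever }\sum_un_uu\text{ is a principal divisor on }C.
\end{equation}

We also note that, if $P\neq0$,
\begin{equation}\label{incl}
M(F_1)\subset M(F_2)\iff F_1\subset F_2 .
\end{equation}
Indeed, take a generating curve and a nonconstant rational function $f$ on it, both over $k$. Any $t\in F_1$ equals $f(u)$ for some $u\in C(F_1)$. If $e(u)\in M(F_2)$, then $u\in C(F_2)$ because $e$ is finite, and so $t\in F_2$.

The last tool is the theorem of Evans and Hrushovski, which we state only in the case that we need.

\begin{teo}[\cite{eh}; see also {\cite[Theorem 4.2]{gis}}]\label{EH}
Let $F$ and $F'$ be fields. Let $L\mapsto L'$ be a bijection from the fields of finite transcendence degree over $F$ to those of finite transcendence degree over $F'$, which preserves inclusions in both directions. Then there is a unique $\sigma\in\Aut(\C)$ such that $\sigma(L)=L'$ for all $L$.
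\end{teo}

\section{The Torelli theorem}\label{s2}

From now on in this section $X$ has Albanese dimension at least two. Let $Y$ be a second smooth connected projective variety, with corresponding data $k',P',V',M'$. We call a $\Q$-linear bijection $\phi:M\to M'$ \emph{compatible} if, for all finite families $x_i,y_i\in M$,
\[
\sum_ix_iy_i=0\ \text{ in }\CH^2(X)\iff\sum_i\phi(x_i)\phi(y_i)=0\ \text{ in }\CH^2(Y).
\]
Our aim is to describe all compatible bijections. The main step is to show that they preserve algebraic dependence.

\begin{oss}\label{symmetric}
If a compatible $\phi$ exists, then $Y$ also has Albanese dimension at least two. Otherwise $P'$ is null by Lemma \ref{cup}. The subspace $U=\phi^{-1}(P'_\Q)$ then satisfies $U\cdot U=0$ and has finite codimension, so $M=U+M(F)$ for some $F$. Proposition \ref{mumford} gives $\langle x,x\rangle_F=0$ for an $F$-generic $x\in P(\C)$, which means $V\cup V=0$. Thus $X$ and $Y$ play symmetric roles.
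\end{oss}

\subsection{Isotropic subspaces}

A subspace $H\subset M$ is \emph{$F$-isotropic} if $\langle H,H\rangle_F=0$. An element $x$ is $F$-isotropic if $\langle x,x\rangle_F=0$, that is, if the cup product vanishes on the image of $\delta_Fx$. A subspace is isotropic if all its elements are.

\begin{lem}\label{iso}
An $F$-isotropic subspace $H\subset M$ is contained either in $M(L)$, for a field $L\supset F$ with $\td(L/F)\leqslant1$, or in $M(F)+B_\Q$, for a null $B$.
\end{lem}
\begin{proof}
Suppose first that some $\delta_Fx$, $x\in H$, has rank at least two. Choose finitely many tensors in $\delta_FH$, including this one, whose images span the same subspace of $V$ as the images of all tensors in $\delta_FH$. Let $\mathcal H$ be their $\C$-span. By bilinearity, the cup product vanishes on the image of every element of $\mathcal H$. The elements of rank at least two form a dense Zariski open subset of $\mathcal H$. By Lemma \ref{cup} it is covered by the countably many linear spaces $\Lie B\otimes\Omega_F$ with $B$ null. One of these therefore contains $\mathcal H$, hence also $\delta_FH$, and we conclude by (\ref{coset}).

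Suppose now that all tensors in $\delta_FH$ have rank at most one. We may assume that they are not all zero. Any two nonzero ones share a factor, since their sum has rank at most one. It follows that $\delta_FH$ lies in $V\otimes\omega$ for one $\omega\in\Omega_F$, or in $v\otimes\Omega_F$ for one $v\in V$.

In the first case choose $x\in H$ with $\delta_Fx\neq0$. Then $\Der_{F_x}$ kills $H$, so $H\subset M(F_x)$.

If the first case does not occur, there are $x,y\in H$ with $\delta_Fx=v\otimes\omega$ and $\delta_Fy=v\otimes\omega'$, where $\omega,\omega'$ are linearly independent. The fields $F_x$ and $F_y$ are distinct and of transcendence degree one over $F$, so $F_x\cap F_y=F$. The line $\C v$ is tangent to the loci of $x_0$ and $y_0$ at these points. It is thus defined over both fields, hence over $F$. The locus of $x_0$ then has constant tangent direction, so it is a translate of an elliptic curve $B$ with $\Lie B=\C v$. We conclude again by Lemma \ref{cup} and (\ref{coset}).
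\end{proof}

The next lemma will exclude the second alternative.

\begin{lem}\label{notnull}
Let $\phi$ be compatible, with $\phi M(F)=M'(F')$. If $L\supsetneq F$ and $B'\subset P'$ is null, then $\phi M(L)\not\subset M'(F')+B'_\Q$.
\end{lem}
\begin{proof}
Suppose the contrary. Then $B'\neq0$ by (\ref{incl}). So $B'_\Q$ is uncountable, and there is $y\in\phi^{-1}(B'_\Q)$ outside $M(L)$. For every $x\in M(L)$ there is $a\in M(F)$ with $\phi(x-a)\in B'_\Q$. Then $(x-a)y=0$, whence $\langle x,y\rangle_F=0$. Choose $\partial\in\Der_L$ with $\partial y\neq0$. We obtain
\[
\partial'x\cup\partial y=0\qquad\text{for all }x\in M(L),\ \partial'\in\Der_F.
\]
Take $x=e(u)$, where $(C,o,e)$ is a generating curve over $F$ and $u$ runs over the infinite set $C(L)\setminus C(F)$. The vectors $\partial'x$ span $V$, because a nonzero invariant $1$-form on $P$ pulls back to a nonzero form on $C$. So $V\cup\partial y=0$, contradicting Lemma \ref{cup}.
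\end{proof}

The reciprocity law forces the image of a curve to be isotropic over some small field, over which we have for the moment no control.

\begin{lem}\label{bounded}
Let $\phi$ be compatible and let $(C,o,e)$ be a curve in $P$. There is a small field $K\supset k'$ such that $\phi(e(u))$ is $K$-isotropic for every $u\in C(\C)$.
\end{lem}
\begin{proof}
Fix a linear form $\ell$ on $H^2(Y,\mathcal O_Y)$ and put
\[
\mu(u)=\ell\,\langle\phi(e(u)),\phi(e(u))\rangle_{k'}\in\textstyle\bigwedge^2\Omega_{k'}.
\]
This $2$-form has rank at most $\dim V'$. By (\ref{rec}), compatibility and Proposition \ref{mumford}, $\mu$ extends to a homomorphism on $\Pic(C)$. If $h$ is the genus of $C$, every divisor is equivalent to a sum of $h$ points plus a multiple of $o$. As $\mu(o)=0$, the elements of the group $\mu(\Pic(C))$ have bounded rank.

Let $\eta$ be one of maximal rank $2r$. Then $\eta^r$ generates $\bigwedge^{2r}U$ for a subspace $U\subset\Omega_{k'}$ of dimension $2r$. For any $\eta'$ in the group we have $(m\eta+\eta')^{r+1}=0$ for all integers $m$. Hence $\eta^r\wedge\eta'=0$, which says that $\eta'$ vanishes modulo $U$.

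Let $\ell$ run over a basis. The finitely many spaces $U$ so obtained lie in the span of finitely many differentials $dt_i$. We take for $K$ the algebraic closure of the field generated by the $t_i$ over $k'$.
\end{proof}

\subsection{Automorphisms that fix the constants}

We now gain control of the field in Lemma \ref{bounded} when the bijection fixes a large field of constants. This is the central computation.

\begin{pro}\label{key}
Let $F$ be large and let $\tau:M\to M$ be a compatible bijection which is the identity on $M(F)$. If $\td(L/F)=1$, then $\tau M(L)\subset M(L_1)$ for a field $L_1$ with $\td(L_1/F)=1$.
\end{pro}
\begin{proof}
By Lemmas \ref{iso} and \ref{notnull} it suffices to show that $\tau M(L)$ is $F$-isotropic. So let $(C,o,e)$ be a curve in $P$ over $F$, let $u\in C(\C)$, and put $z=\tau(e(u))$. We must prove that $z$ is $F$-isotropic.

\medskip
\textit{Step 1. A quotient of the Jacobian.}
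Let $J$ be the Jacobian of $C$. By (\ref{rec}) there is a homomorphism $q:J(\C)\to\CH^2(X)$ with $q(w-o)=e(w)^2$. For a field $K$, let $I_K\subset\CH^2(X)$ be the span of the products $M(K)\cdot M$.

Consider the abelian subvarieties of $J$ whose complex points are mapped by $q$ into $I_K$ for some small $K$. They are closed under sums, so there is a largest one, $N$. Let $F_0\subset F$ be a small field of definition of $X$ and of $(C,o,e)$. Then $N$ is defined over $F_0$, and $q$ commutes with $\Aut(\C/F_0)$. Since $F$ is large, an element of this group carries any given small field into $F$. After enlarging $F_0$ inside $F$ we therefore have
\begin{equation}\label{N}
q(N(\C))\subset I_{F_0}.
\end{equation}

We claim that, for every small field $K\supset F_0$ and every $\gamma\in J(\C)$,
\begin{equation}\label{rational}
q(\gamma)\in I_K\ \Longrightarrow\ \text{the image of $\gamma$ in $J/N$ is defined over $K$.}
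\end{equation}
Indeed, $I_K$ is stable under $\Aut(\C/K)$, so $q$ maps all generic points of the locus $Z$ of $\gamma$ over $K$ into $I_K$. By Lemma \ref{gen} it maps $\langle Z-Z\rangle$ into $I_K$. Hence $\langle Z-Z\rangle\subset N$, and the image of $Z$ in $J/N$ is a point.

\medskip
\textit{Step 2. A relation with independent terms.}
By Lemma \ref{bounded} there is a small field $K\supset F_0$ such that $z\in M(K)$ and $\tau(e(w))$ is $K$-isotropic for every $w\in C(\C)$. Let $b=\dim J/N$. Since $F$ is large, we can choose $c_1,\dots,c_b\in C(F)$ which form a $K$-generic point of $C^b$. Put $\gamma=\sum_i(c_i-o)$. The sum map $C^b\to J/N$ is surjective, because $C$ spans $J/N$. So $\gamma$ maps to a $K$-generic point of $J/N$, and there are $w_1,\dots,w_b\in C(\C)$ with
\[
(u-o)+\gamma-\sum_j(w_j-o)\in N(\C).
\]
Apply $q$ and use (\ref{N}). The result is a quadratic relation in $M$, to which we apply $\tau$. Since $\tau$ fixes $M(F_0)$ and the $e(c_i)$, we find, with $z_j=\tau(e(w_j))$,
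\begin{equation}\label{relation}
z^2+\sum_{i=1}^be(c_i)^2-\sum_{j=1}^bz_j^2\in I_{F_0}.
\end{equation}

Each $z_j$ is $K$-isotropic. If $\delta_Kz_j$ has rank at most one, put $K_j=K_{z_j}$. Otherwise Lemma \ref{iso} gives $z_j=a+y$ with $a\in M(K)$ and $y^2=0$, and we put $K_j=K$. In both cases $z_j^2\in I_{K_j}$ and $\td(K_j/K)\leqslant1$.

Let $K^*$ be the smallest field containing $K$ and the $K_j$. By (\ref{relation}), $q(\gamma)=\sum_ie(c_i)^2$ lies in $I_{K^*}$. Then (\ref{rational}) gives $\td(K^*/K)\geqslant b$. Therefore every $\delta_Kz_j$ has rank exactly one, and the fields $K_j$ are algebraically independent over $K$. We can thus choose $\partial_1,\dots,\partial_b\in\Der_K$ with
\[
\partial_jz_j\neq0,\qquad\partial_jz_i=0\quad(i\neq j).
\]

\medskip
\textit{Step 3. The infinitesimal invariant of the relation.}
The tensor $\delta_{F_0}e(c_i)$ has rank at most one, because $(C,o,e)$ is defined over $F_0$. So Proposition \ref{mumford}, applied to (\ref{relation}) over $F_0$, gives
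\begin{equation}\label{inv}
\langle z,z\rangle_{F_0}=\sum_{j=1}^b\langle z_j,z_j\rangle_{F_0}.
\end{equation}
Evaluate this on $(\partial_j,\partial)$, with $\partial\in\Der_{F_0}$ arbitrary. As $\partial_jz=0$, we get $\partial_jz_j\cup\partial z_j=0$. The whole image of $\delta_{F_0}z_j$ is thus annihilated by the nonzero vector $\partial_jz_j$. By Lemma \ref{cup}(i), $z_j$ is $F_0$-isotropic. Now (\ref{inv}) shows that $z$ is $F_0$-isotropic, hence $F$-isotropic.
\end{proof}

\subsection{The automorphism $\sigma$}

Fix a compatible bijection $\phi:M\to M'$. We call a pair of large fields $(F,F')$ \emph{matched} if $\phi M(F)=M'(F')$. Matched pairs exist. Indeed, by countability we can construct increasing sequences of large fields with $\phi M(F_i)\subset M'(F'_i)$ and $\phi^{-1}M'(F'_i)\subset M(F_{i+1})$, and then take their unions.

\begin{pro}\label{step}
Let $(F,F')$ be matched and let $\td(L/F)=1$. There is a field $L'$ with $\td(L'/F')=1$ such that $(L,L')$ is matched.
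\end{pro}
\begin{proof}
There are countably many curves in $P$ over $F$. Applying Lemma \ref{bounded} to each of them, we find a field $K'\supset F'$ with the following property: if $y\in M$ and $\td(F_y/F)\leqslant1$, then $\phi(y)$ is $K'$-isotropic.

Let $x\in M(L)$ and $x'=\phi(x)$. Choose $s\in\Aut(\C/F')$ such that $s(F'_{x'})$ is algebraically independent of $K'$ over $F'$. The bijection $\tau=\phi^{-1}s\phi$ of $M$ is compatible and fixes $M(F)$ pointwise. By Proposition \ref{key}, $\tau(x)$ is defined over a field of transcendence degree one over $F$. Hence $s(x')=\phi(\tau(x))$ is $K'$-isotropic. By the choice of $s$, the tensors $\delta_{K'}s(x')$ and $\delta_{F'}s(x')$ have the same image in $V'$. So $s(x')$ is $F'$-isotropic, and the same is true of its conjugate $x'$.

We have shown that $\phi M(L)$ is $F'$-isotropic. By Lemmas \ref{iso} and \ref{notnull} it lies in $M'(L')$ for some $L'$ with $\td(L'/F')=1$. The same argument for $\phi^{-1}$ gives $\phi^{-1}M'(L')\subset M(L_2)$ with $\td(L_2/F)=1$. By (\ref{incl}) we have $L\subset L_2$, so $L=L_2$ and $\phi M(L)=M'(L')$.
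\end{proof}

\begin{cor}\label{sigma}
Let $(F,F')$ be matched. There is $\sigma\in\Aut(\C)$ such that $\phi M(L)=M'(\sigma L)$ for every field $L$ of finite transcendence degree over $F$.
\end{cor}
\begin{proof}
By induction on the transcendence degree, every such $L$ is matched with a field $L'$ of the same transcendence degree over $F'$, and conversely. By (\ref{incl}), $L\mapsto L'$ is a bijection preserving inclusions in both directions. Apply Theorem \ref{EH}.
\end{proof}

\subsection{The quasi-isogeny $\alpha$}

Infinitesimal invariants determine $\phi$ only modulo constants. We remove this ambiguity with the following positivity statement. The use of the Abel--Jacobi map in its proof is in the spirit of \cite{rs}.

\begin{lem}\label{neg}
Let $Y$ have dimension $n$ and Albanese dimension at least two, and let $H$ be ample on $Y$. The form $\beta(D,D')=\deg(D\,D'H^{n-2})$ is negative definite on
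\[
R=\{D\in\CH^1(Y)\mid D\cdot P'_\Q=0\}.
\]
\end{lem}
\begin{proof}
Take a generating curve $C$ in $P'$, given by a divisor class $\lambda$ on $C\times Y$. We normalize $\lambda$ so that its cohomology class is $\sum_i\epsilon_i\otimes f_i$, where the $f_i$ are a basis of $H^1(Y,\Q)$ and the $\epsilon_i\in H^1(C,\Q)$ are linearly independent.

Let $D\in R$. The cycle $\lambda\cdot\mathrm{pr}_Y^*D$ vanishes on every fibre over $C$. By \cite{bs} it is supported on finitely many fibres:
\begin{equation}\label{fibres}
\lambda\cdot\mathrm{pr}_Y^*D=\sum_j(u_j-o)\times D_j+o\times D_0,\qquad D_j,D_0\in\CH^1(Y).
\end{equation}
The K\"unneth component in $H^1(C)\otimes H^3(Y)$ gives $[D]\cup H^1(Y)=0$. Let $\theta$ be the pull-back of an ample class on the Albanese variety. Its cohomology class is a sum of products of classes of degree one, so $\beta(D,\theta)=0$. Moreover $\beta(\theta,\theta)>0$. By the Hodge index theorem, $\beta(D,D)<0$ unless $D\in P'_\Q$.

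It remains to show that $D=0$ if $D\in P'_\Q$. In this case all terms of (\ref{fibres}) are homologically trivial. Project their Abel--Jacobi invariants to the rational intermediate Jacobian of the quotient
\[
W=H^1(C,\Q)\otimes\bigl(H^2(Y,\Q)/\NS(Y)_\Q\bigr)
\]
of $H^3(C\times Y,\Q)$. The right side gives zero. The left side gives the image of $D$ under the map induced by the morphism of Hodge structures
\[
H^1(Y,\Q)\to W(1),\qquad f\mapsto\sum_i\epsilon_i\otimes(f_i\cup f).
\]
If this morphism had a kernel, the complexified kernel would contain a nonzero $v\in V'$ with $V'\cup v=0$, against Lemma \ref{cup}. It is therefore injective, and it splits because the Hodge structures are polarizable. Hence $D=0$.
\end{proof}

For $\sigma\in\Aut(\C)$ we denote by $\sigma_*:\CH^*(X)\to\CH^*(X^\sigma)$ the ring isomorphism given by base change.

\begin{teo}\label{main}
Let $X$ and $Y$ be smooth connected complex projective varieties, with $X$ of Albanese dimension at least two. Let $M\subset\CH^1(X)$ and $M'\subset\CH^1(Y)$ be subspaces containing $\Pic^0(X)_\Q$ and $\Pic^0(Y)_\Q$, and let $\phi:M\to M'$ be a compatible bijection. Then there are a unique $\sigma\in\Aut(\C)$ and a unique quasi-isogeny $\alpha:\Pic^0(X^\sigma)\to\Pic^0(Y)$ such that
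\[
\phi=\alpha\circ\sigma_*\qquad\text{on }\Pic^0(X)_\Q .
\]
\end{teo}
\begin{proof}
Take $\sigma$ from Corollary \ref{sigma}, and replace $X$ by $X^\sigma$ and $\phi$ by $\phi\sigma_*^{-1}$. Now $X$ and $Y$ are defined over one field $F$, and $\phi M(L)=M'(L)$ for all $L$ of finite transcendence degree over $F$. In Steps 1--3, generic and independent refer to $F$.

\medskip
\textit{Step 1. Construction of $\alpha$.}
This step is a differential version of a standard argument on generic types \cite{zie}. Let $x\in P(\C)$ be generic, and choose $x'\in P'(\C)$ congruent to $\phi(x)$ modulo $M'(F)$. Since $x'$ is defined over $F_x$, there is a linear map $A_x:V\to V'$ with
\[
\partial\phi(x)=A_x(\partial x)\qquad\text{for all }\partial\in\Der_F.
\]
Its graph is the tangent space at $(x,x')$ to the locus of this point, so $A_x$ is defined over $F_x$.

If $x,y$ are independent generic points, then $x+y$ is generic and $(\partial x,\partial y)$ takes every value in $V\times V$. Additivity of $\phi$ gives $A_x=A_{x+y}=A_y$. Hence $A_x$ is one and the same map $A$ for all generic $x$, and it is defined over $F_x\cap F_y=F$. The locus of $(x,x')$ thus has constant tangent space. It is therefore a translate of an abelian subvariety of $P\times P'$ whose Lie algebra is the graph of $A$. So $A$ is the differential of some $\alpha\in\Hom(P,P')\otimes\Q$.

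We have $\delta_F(\phi(x)-\alpha(x))=0$ for generic $x$, and generic points generate $P(\C)$. Hence $c=\phi-\alpha$ is a homomorphism
\[
c:P(\C)\to M'(F).
\]
Since $\phi$ induces a bijection $M/M(F)\to M'/M'(F)$, the map $\alpha$ induces a bijection $P(\C)/P(F)\to P'(\C)/P'(F)$. It is therefore a quasi-isogeny.

\medskip
\textit{Step 2. The image of $c$ lies in the space $R$ of Lemma \ref{neg}.}
Let $(C,o,e)$ be a generating curve in $P$ over $F$, and write $c_u=c(e(u))$. The relation (\ref{rec}) holds for $\phi\circ e$ by compatibility. It also holds for $\alpha\circ e$, a multiple of which is a morphism. Subtracting, we find
\begin{equation}\label{cross}
\sum_{i=1}^d\bigl(2\,\alpha(e(u_i))\,c_{u_i}+c_{u_i}^2\bigr)=0\qquad\text{whenever }u_1+\dots+u_d\sim d\,o .
\end{equation}

Fix $d$ such that $d\,o$ is very ample. Any two independent generic points $u_1,u_2$ of $C$ belong to a generic divisor $u_1+\dots+u_d$ of $|d\,o|$. The monodromy group of the hyperplane sections of a projective curve is the full symmetric group \cite[Chapter III, \S1]{acgh}. So some element of $\Aut(\C/F)$ exchanges $u_1$ and $u_2$ and fixes the other $u_i$. It fixes all the classes $c_{u_i}$, since they lie in $M'(F)$. Applying it to (\ref{cross}) and subtracting gives
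\[
(c_{u_1}-c_{u_2})\cdot\alpha\bigl(e(u_1)-e(u_2)\bigr)=0.
\]
The first factor is fixed by $\Aut(\C/F)$, while the conjugates of the second generate $P'_\Q$ by Lemma \ref{gen}. Hence $c_{u_1}-c_{u_2}\in R$. By Lemma \ref{gen} again, $c(P(\C))\subset R$.

\medskip
\textit{Step 3. Vanishing of $c$.}
Now (\ref{cross}) reads $\sum_ic_{u_i}^2=0$. By Lemma \ref{neg} every $c_{u_i}$ is zero. Each point of $C$ belongs to a divisor of $|d\,o|$, and $e(C)$ generates $P(\C)$. So $c=0$.

\medskip
\textit{Step 4. Uniqueness.}
It suffices to show that $\sigma$ is the identity if $\sigma_*$ agrees on $P_\Q$ with a quasi-isogeny $P\to P^\sigma$. Choose a field $F\supset k$ with $\sigma F=F$. For every $L\supset F$, the image of $P(L)\otimes\Q$ is both $P^\sigma(\sigma L)\otimes\Q$ and $P^\sigma(L)\otimes\Q$. Thus $\sigma L=L$ by (\ref{incl}), and we conclude by the uniqueness in Theorem \ref{EH}.
\end{proof}

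\begin{cor}\label{ring}
Let $X$ have Albanese dimension at least two, and let $\Phi:\CH^*(X)\to\CH^*(Y)$ be any ring isomorphism. Then $\Phi$ preserves the ideals $\CH^{\geqslant1}$ and $\CH^{\geqslant2}$. The induced bijection $\CH^1(X)\to\CH^1(Y)$ is given on $\Pic^0(X)_\Q$ by $\alpha\circ\sigma_*$, with $\sigma$ and $\alpha$ as in Theorem \ref{main}.
\end{cor}
\begin{proof}
The ideal $\mathfrak m=\CH^{\geqslant1}(X)$ is the nilradical, and $n=\dim X$ is the largest integer with $\mathfrak m^n\neq0$. So $\dim Y=n$. We claim that
\[
\CH^{\geqslant2}(X)=\{z\in\mathfrak m\mid z\,\mathfrak m^{n-1}=0\}.
\]
One inclusion is clear. Suppose that $D\in\CH^1(X)$ annihilates $\mathfrak m^{n-1}$, and let $H$ be ample. Then $DH^{n-1}=D^2H^{n-2}=0$, so $D\in P_\Q$ by the Hodge index theorem. By hard Lefschetz, intersection with $H^{n-1}$ gives an isogeny from $P$ to the Albanese variety. Hence $D=0$. The same argument applies to $Y$.

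Thus $\Phi$ induces a bijection $\phi$ between the quotients $\CH^{\geqslant1}/\CH^{\geqslant2}=\CH^1$. If $\sum x_iy_i=0$ for divisor classes $x_i,y_i$, then the component of degree two of $\sum\Phi(x_i)\Phi(y_i)=0$ is $\sum\phi(x_i)\phi(y_i)=0$. The same holds for $\Phi^{-1}$. So $\phi$ is compatible, and Theorem \ref{main} applies.
\end{proof}

\begin{cor}\label{ab}
Let $A$ and $B$ be complex abelian varieties with $\dim A\geqslant2$. The following are equivalent:
\begin{enumerate}
\item[\textup{(a)}] the rings $\CH^*(A)$ and $\CH^*(B)$ are isomorphic;
\item[\textup{(b)}] the Grothendieck rings of vector bundles $K_0(A)\otimes\Q$ and $K_0(B)\otimes\Q$ are isomorphic;
\item[\textup{(c)}] the rings $\CH_0(A)$ and $\CH_0(B)$, with the Pontryagin product, are isomorphic;
\item[\textup{(d)}] $B$ is isogenous to $A^\sigma$ for some $\sigma\in\Aut(\C)$.
\end{enumerate}
\end{cor}
\begin{proof}
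The Chern character shows that (a) and (b) are equivalent. Pull-back and push-forward by an isogeny are bijective on rational Chow groups \cite{beau}, so (d) implies (a) and (c). By Corollary \ref{ring}, (a) implies (d).

The Fourier transform \cite{beau} identifies the Pontryagin ring $\CH_0(A)$ with the span of the classes $\exp(D)$ in $\CH^*(\widehat A)$, for $D\in\Pic^0(\widehat A)=A$. This span is the graded subalgebra generated by $\Pic^0(\widehat A)_\Q$. If $\mathfrak m$ is its nilradical, then $\mathfrak m/\mathfrak m^2=\Pic^0(\widehat A)_\Q$. As in the last proof, an isomorphism in (c) induces a compatible bijection $\Pic^0(\widehat A)_\Q\to\Pic^0(\widehat B)_\Q$. Theorem \ref{main} gives (d).
\end{proof}

\begin{oss}
For a curve $C$ of positive genus, Corollary \ref{ring} shows that $\CH^*(C\times C)$ determines the Jacobian $JC$ up to isogeny and conjugation.

If $C$ is very general of genus at least $4$, then $JC$ is isogenous to the Jacobian of no other curve \cite{bp}, and its endomorphism ring is $\Z$. We then obtain a counterpart of the Torelli theorem for couples of \cite{rav}. Let $C'$ be any curve, and let a ring isomorphism $\CH^*(JC)\to\CH^*(JC')$ carry $D\in\Pic^0(JC)=\Pic^0(C)$ to $D'\in\Pic^0(C')$. Then an isomorphism of schemes $C\to C'$ carries $D$ to a nonzero rational multiple of $D'$ in $\Pic^0(C')_\Q$.
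\end{oss}

\begin{oss}\label{sharp}
1) All curves of positive genus have isomorphic rational Chow rings. More generally, if $X$ has Albanese dimension one, then $P$ is null and every linear automorphism of $P_\Q$ is compatible. So the hypothesis of Theorem \ref{main} is necessary.

2) Integral Chow rings do not determine an abelian variety up to conjugation. Let $(A,\Theta)$ be a principally polarized abelian surface of Picard number one. With integral coefficients,
\[
\CH^1(A)=\Z\Theta\oplus P(\C),\qquad\CH^2(A)=\Z o\oplus\Theta\cdot P(\C)\oplus T(A).
\]
Here $o$ is a class with $2o=\Theta^2$, multiplication by $\Theta$ is injective on $P(\C)$, and the Albanese kernel $T(A)$ is uniquely divisible \cite{roit}. Since $P(\C)\cong(\Q/\Z)^4\oplus P_\Q$, the integral ring is determined by the product $P_\Q\times P_\Q\to T(A)$, which is an isogeny invariant. If $A$ is defined over $\overline\Q$, it has finitely many conjugates, but it is isogenous to infinitely many principally polarized surfaces.

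3) The Bloch--Beilinson conjecture predicts that $T(A)=0$ for cycles over $\overline\Q$. All the surfaces in 2) defined over $\overline\Q$ would then have the same Chow ring over that field. Corollary \ref{ab} applies to these surfaces too, by means of their complex cycles.
\end{oss}

\section{Zero-cycles and holomorphic forms}\label{s3}

Once the Picard variety is known, exterior products with its points force a map between groups of zero-cycles to be essentially algebraic. In this section $X,Y,T,T'$ are arbitrary smooth connected projective varieties. We now write $P=\Pic^0(T)$ and $P'=\Pic^0(T')$, and we assume that both are nonzero. Put
\[
R_X=\{z\in\CH_0(X)\mid z\times P_\Q=0\},\qquad R_Y=\{z\in\CH_0(Y)\mid z\times P'_\Q=0\},
\]
where the products are taken in $\CH^*(X\times T)$ and $\CH^*(Y\times T')$.

We say that a map $G:X(\C)\to\CH_0(Y)/R_Y$ \emph{satisfies reciprocity} if
\[
\sum_un_u\,G(f(u))\times e(u)=0\quad\text{in }\CH^*(Y\times T')
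\]
for every smooth projective curve $C$, all morphisms $f:C\to X$ and $e:C\to P'$, and every principal divisor $\sum n_uu$ on $C$. Such maps obey an identity principle.

\begin{lem}\label{identity}
Let $F$ be a large field of definition of $X$, $Y$ and $T'$. If $G$ satisfies reciprocity and vanishes on $X(F)$, then $G=0$.
\end{lem}
\begin{proof}
By induction on the transcendence degree over $F$, it suffices to show that $G\circ f=0$ for every morphism $f:C\to X$ from a smooth projective curve over $F$. Passing to a cover of $C$, we may assume that there is a morphism $e:C\to P'$ over $F$ such that $e(C)-e(C)$ spans $P'$. Let $h\geqslant1$ be the genus of $C$.

Fix $u\in C(\C)$ and a representative $z$ of $G(f(u))$. Let $K$ be a small field over which all these data are defined. Choose $c_0,\dots,c_h\in C(F)$ forming a $K$-generic point of $C^{h+1}$, and write
\[
u+c_1+\dots+c_h\sim c_0+w_1+\dots+w_h .
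\]
Then $(w_1,\dots,w_h)$ is a $K$-generic point of $C^h$. Let $z_j$ represent $G(f(w_j))$. Reciprocity for the morphism $e-e(w_1)$ gives
\begin{equation}\label{spec}
z\times\bigl(e(u)-e(w_1)\bigr)=\sum_{j=2}^hz_j\times\bigl(e(w_j)-e(w_1)\bigr).
\end{equation}

Let $K_1$ be the algebraic closure of $K(w_1)$. Spread out the $z_j$ and $w_j$ over a smooth projective $K_1$-variety $S$, so that $(w_2,\dots,w_h)$ becomes a surjective morphism $S\to C^{h-1}$. The right side of (\ref{spec}) is the value at a generic point of a correspondence from $S$ to $Y\times T'$, and the left side is defined over $K_1$. By conjugation and Lemma \ref{gen}, the equality holds at every point of $S$. At a point above $(w_1,\dots,w_1)$ the right side is zero.

Hence $z\times(e(u)-e(w))=0$ for $w=w_1$, and by conjugation for every $K$-generic $w\in C(\C)$. By Lemma \ref{gen} we get $z\in R_Y$.
\end{proof}

\begin{pro}\label{corr}
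If $G$ satisfies reciprocity, there is a correspondence $\Gamma\in\CH^{\dim Y}(X\times Y)$ such that $G(x)=\Gamma_*[x]$ modulo $R_Y$ for every $x\in X(\C)$.
\end{pro}
\begin{proof}
Let $F$ be as in Lemma \ref{identity}. Choose a field $F_1\supset F$ over which the countably many values of $G$ on $X(F)$ have representatives. For $s\in\Aut(\C/F_1)$, the map $G-sGs^{-1}$ satisfies reciprocity and vanishes on $X(F)$. So it is zero, and $G$ commutes with $\Aut(\C/F_1)$.

Let $\eta$ be an $F_1$-generic point of $X$, and let $L$ be the algebraic closure of $F_1(\eta)$. Spread out a representative of $G(\eta)$ over a smooth projective $L$-variety $S$. Modulo $R_Y$, the resulting family of zero-cycles is constant on the $L$-generic points of $S$, hence on all points by Lemma \ref{gen}. So $G(\eta)$ has a representative over $L$. Averaging its finitely many Galois conjugates, we get a representative over the function field $F_1(\eta)$. Let $\Gamma$ be its closure in $X\times Y$. By equivariance, $G(x)=\Gamma_*[x]$ modulo $R_Y$ for all $F_1$-generic $x$.

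The difference $G'(x)=G(x)-\Gamma_*[x]$ satisfies reciprocity and vanishes at the $F_1$-generic points. As in Lemma \ref{gen}, any $x$ equals $f(u)$ for a curve $f:C\to X$ on which $u$ is linearly equivalent to a divisor whose points have $F_1$-generic images. Reciprocity for the constant morphisms $C\to P'$ then gives $G'(x)\times P'_\Q=0$, that is, $G'(x)=0$.
\end{proof}

Let $H^p_{\mathrm{tr}}(X)$ be the smallest rational sub-Hodge structure of $H^p(X,\Q)$ whose complexification contains $H^{p,0}(X)$.

\begin{teo}\label{periods}
Assume that $\Pic^0(T)\neq0$ and that $X\times T$ has Albanese dimension at least two. Let
\[
\Phi:\CH^*(X\times T)\to\CH^*(Y\times T')
\]
be an isomorphism of graded rings which carries $\CH^*(X)$ onto $\CH^*(Y)$ and $\CH^*(T)$ onto $\CH^*(T')$. Then there are $\sigma\in\Aut(\C)$ and an algebraic correspondence from $X^\sigma$ to $Y$ which induces isomorphisms of Hodge structures
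\[
H^p_{\mathrm{tr}}(Y)\cong H^p_{\mathrm{tr}}(X^\sigma)\qquad\text{for all }p .
\]
\end{teo}
\begin{proof}
Apply Corollary \ref{ring}, and replace $X$ and $T$ by their conjugates under $\sigma$. Then $\Phi$ is a quasi-isogeny on $\Pic^0(X\times T)_\Q$. Since it carries $\CH^1(T)$ onto $\CH^1(T')$, it restricts to a quasi-isogeny $\alpha:P\to P'$. In particular $P'\neq0$. Moreover $\dim X=\dim Y$, and $\Phi$ restricts to a bijection $\psi:\CH_0(X)\to\CH_0(Y)$ with
\[
\Phi(z\times D)=\psi(z)\times\alpha(D)\qquad(D\in P_\Q).
\]
Hence $\psi(R_X)=R_Y$.

The map $x\mapsto\psi[x]$ satisfies reciprocity. Indeed, for morphisms $f:C\to X$ and $e:C\to P'$, the map $u\mapsto[f(u)]\times\alpha^{-1}(e(u))$ is given by a correspondence. It therefore kills principal divisors, and we apply $\Phi$ to this relation. By Proposition \ref{corr} there is a correspondence $\Gamma$ with $\Gamma_*\equiv\psi$ modulo $R_Y$. In the same way there is $\Gamma'$ with $\Gamma'_*\equiv\psi^{-1}$ modulo $R_X$. So $\Xi=\Gamma'\circ\Gamma-\Delta_X$ maps $\CH_0(X)$ into $R_X$.

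Choose a smooth curve $\Lambda\subset T$ such that $P\to\Pic^0(\Lambda)$ has finite kernel, and a nonconstant morphism from a smooth projective curve $C$ to $P$. They give a correspondence $\lambda$ from $C$ to $\Lambda$ with $\lambda^*\xi\neq0$ for some holomorphic $1$-form $\xi$ on $\Lambda$. By the definition of $R_X$, the correspondence $\Xi\times\lambda$ from $X\times C$ to $X\times\Lambda$ acts as zero on zero-cycles. By the generalized Mumford theorem \cite[Chapter 10]{voi3}, it acts as zero on holomorphic forms. Thus
\[
\mathrm{pr}_X^*(\Xi^*\omega)\wedge\mathrm{pr}_C^*(\lambda^*\xi)=0\qquad\text{for all }\omega\in H^{p,0}(X),
\]
which forces $\Xi^*\omega=0$. The kernel of $\Xi^*$ is a rational sub-Hodge structure, so it contains $H^p_{\mathrm{tr}}(X)$.

The same holds for $\Gamma\circ\Gamma'-\Delta_Y$. Since morphisms of Hodge structures preserve $H^p_{\mathrm{tr}}$, the maps $\Gamma^*$ and $\Gamma'^*$ are inverse isomorphisms between $H^p_{\mathrm{tr}}(Y)$ and $H^p_{\mathrm{tr}}(X)$.
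\end{proof}

\begin{oss}
The hypotheses hold for $T=X$ if $X$ is irregular, and for every $X$ if $T$ is an abelian surface. We do not know whether $\CH^*(X\times X)$ alone determines $H^2_{\mathrm{tr}}(X)$ up to conjugation when $X$ is a regular surface.
\end{oss}

\end{document}
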